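# Decoupling singularities from moduli spaces of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Madsen–Weiss theorem describes the stable homology of the moduli space of smooth curves. We extend it to irreducible curves with complete intersection singularities of any prescribed open class. When all such singularities are allowed, the stable homology is that of the space $\Omega^{\infty+2}MU$ representing complex cobordism, so it is torsion-free and concentrated in even degrees. For planar singularities the stable range has slope $2/3$, while in general it is only polylogarithmic in the genus. The proof treats singular points as particles which can collide, and decouples them from the curve.

## 1. Introduction

For $g\ge2$, let $\mathcal M_g^{\rm lci}$ be the moduli stack of integral projective complex curves of arithmetic genus $g$ which are local complete intersections. It is smooth, and it contains the stack $\mathcal M_g$ of smooth curves as a dense open substack. By the homology of a stack we mean that of its homotopy type. We call a map a *$d$-equivalence* if its relative integral homology vanishes in degrees $\le d$. Such a map is a homology isomorphism in degrees $<d$.

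By Harer stability and the Madsen–Weiss theorem [Ha, MW], the homology of $\mathcal M_g$ agrees in a range with that of a component of $\Omega^\infty\mathrm{MTSO}(2)$. Rationally, this is Mumford's conjecture. In this paper we address the corresponding problem for singular curves. We keep the curves irreducible, since the rank of $H^2(\overline{\mathcal M}_g)$ already grows with $g$.

For nodes the problem has been studied before. Galatius and Eliashberg announced a Madsen–Weiss theorem for a nodal partial compactification [GE]. Ebert and Giansiracusa showed that Pontryagin–Thom maps along boundary divisors of $\overline{\mathcal M}_g$ are surjective in homology in a range [EG]. Beyond nodes we know of no determination of the stable homology, even rationally. The new difficulty is that singular points collide and form worse ones, which eventually have moduli.

The universal curve over $\mathcal M_g^{\rm lci}$ has smooth total space. Its projection $\pi$ therefore defines a class in $MU^{-2}$, that is, a map $\alpha$ to a component $\Omega^{\infty+2}_gMU$ of $\Omega^{\infty+2}MU$.

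**Theorem A.** *Let $d\geq1$. The map*
$$\alpha:\mathcal M_g^{\rm lci}\longrightarrow\Omega_g^{\infty+2}MU$$
*is a $d$-equivalence if $g\ge(d+2)^{\sqrt d+3}$. If $g<2^n-1$, it is not injective on rational cohomology in degree $2n(n+1)-2$.*

The stable range thus lies between constant multiples of $(\log g/\log\log g)^2$ and $(\log g)^2$. We do not close this gap. In relative dimension zero there is a motivic analogue of Theorem A, describing algebraic cobordism by finite lci schemes [EHKSY].

For a partition $\lambda$, let $s_\lambda(T_\pi)$ be the Schur class of the virtual tangent bundle of $\pi$. Put $\kappa_\lambda=\pi_!s_\lambda(T_\pi)$, a class of degree $2|\lambda|-2$.

**Corollary B.** *Let $g\ge(d+2)^{\sqrt d+3}$. The following hold in degrees $<d$.*

1. *$H^*(\mathcal M_g^{\rm lci};\mathbb Z)$ is torsion-free and vanishes in odd degrees.*
2. *$H^*(\mathcal M_g^{\rm lci};\mathbb Q)$ is the polynomial ring on the $\kappa_\lambda$ with $|\lambda|\ge2$.*
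3. *The substack of curves of embedding dimension $\le e$ at every point has as rational cohomology the polynomial ring on the $\kappa_\lambda$ with $|\lambda|\ge2$ and $\lambda_{e+1}<e$.*

*For $e\le2$, part 3 holds in degrees $\le\frac23g-1$ for all $g\geq 2$.*

The case $e=1$ is Mumford's conjecture, which we use as an input.

### 1.1. Curves with prescribed singularities

Let $\tau$ be an open class of complete intersection curve singularities (Definition 2.2). Examples are nodes, the $A_j$ with $j\le r$, and all planar singularities. Let $\mathcal M^\tau_{g,b}$ be the stack of integral curves with singularities in $\tau$ and with $b$ distinct smooth points, each carrying a nonzero tangent vector. In Section 4.1 we define a Thom spectrum $\mathrm{MT}\tau$ and a map $\alpha$ from $\mathcal M^\tau_{g,b}$ to a component $Y_g^\tau$ of $\Omega^\infty\mathrm{MT}\tau$.

**Theorem C.** *For every class $\tau$, every $b\ge0$ and every $d\ge1$, the map $\alpha:\mathcal M^\tau_{g,b}\to Y_g^\tau$ is a $d$-equivalence if $g\ge(d+2)^{\sqrt d+3}$. If the singularities in $\tau$ are planar, it suffices that $2g\ge3d$.*

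In particular, the homology is independent of $g$ and $b$ in these ranges.

The method comes from the decoupling theorem of Basualdo Bonatto [BB], which builds on [BT]. There, labelled particles on a surface of high genus are shown to behave homologically like free particles in $\mathbb R^\infty$, even when they may collide. Our particles are the singular points. We build a bounded class $\tau$ out of *elementary strata* $\eta$ (Section 4.2), each with a classifying space $S_\eta$ and a constant $\delta$-invariant. Let $\mathcal M^\tau_{g,b}[\eta,k]$ be the stack of curves in $\mathcal M^\tau_{g,b}$ together with $k$ distinct ordered points of type $\eta$.

**Theorem D** (Decoupling Theorem for Singular Points). *Let $\eta$ be an elementary stratum of a bounded class $\tau$. The map*
$$\mathcal M^\tau_{g,b}[\eta,k]\longrightarrow Y_g^\tau\times S_\eta^k$$
*is a $d$-equivalence whenever the hypothesis of Theorem C holds with $g-k\delta$ in place of $g$.*

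We prove Theorems C and D together, by induction on $d$.

Classifying spaces of singularities and their Thom spectra are due to Kazarian, Rimányi and Szűcs [Ka, RS, Sz]. In particular, the fibration associated with adding a stratum is modelled on that of [Sz]. Those works classify singular maps up to cobordism and impose no condition on the genus or connectivity of the fibres. For recent stability results in which zeros of differentials on smooth curves play a comparable role, see [To].

### 1.2. Outline of the paper

Section 2 collects background on jets and moduli stacks. Section 3 proves a topological criterion by filtering a configuration space by the number of particles. Section 4 constructs $\alpha$ and proves the decoupling theorem, and then deduces Theorem C, Theorem A and Corollary B.

## 2. Preliminaries

### 2.1. Homology equivalences in a range

For $d<0$, every map is a $d$-equivalence. An equivariant $d$-equivalence induces a $d$-equivalence of homotopy quotients.

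**Lemma 2.1.** *Let $q:V\to V_0$ be a smooth morphism of smooth complex varieties. Let $u:V\to Y$ be a continuous map whose restriction to every fibre of $q$ is a $d$-equivalence. Then $(u,q):V\to Y\times V_0$ is a $d$-equivalence.*

*Proof.* By generic topological triviality [Ve], $V_0$ has a finite filtration by open sets with smooth differences, over each of which $q$ is a topological fibre bundle. Over each difference the claim follows from the Serre spectral sequence. Since $q$ is smooth, the normal bundles of the differences pull back to those of their preimages. The Thom isomorphisms and the long exact sequences of the filtration finish the proof. ∎

### 2.2. Jets and classes of singularities

A *singularity* is an isomorphism class of germs of reduced complete intersection curves, the smooth germ included. It is defined by a map germ $f:(\mathbb C^{a+1},0)\to(\mathbb C^a,0)$. Its invariant $\delta$ is the colength of its local ring in the normalisation.

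Fix a jet order $m$. Let $\hat J_a$ be the space of polynomial maps $\mathbb C^{a+1}\to\mathbb C^a$ of degree $\le m$, and let $J_a\subset\hat J_a$ consist of those vanishing at $0$. The *contact group* $\mathcal K_a$ consists of the $m$-jets of automorphisms
$$(z,y)\mapsto(h(z),\psi(z,y)),\qquad h(0)=0,\quad\psi(z,0)=0.$$
It acts on $J_a$ through graphs, and it is an extension of $GL_{a+1}\times GL_a$ by a unipotent group. We use two standard facts.

**(J1)** Given $D$, the following holds for all large $m$ and all $a$. If $f$ defines a singularity with $\delta\le D$, then any germ with the same $(m-1)$-jet is obtained from $f$ by a contact transformation with identity linear part. The jets of these $f$ form a Zariski open subset of $J_a$, whose orbits correspond to singularities. Their embedding dimension is at most $D+1$.

This combines finite determinacy [BdPW], the bound $2\delta$ on the Tjurina number [LS], and semicontinuity of $\delta$.

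**(J2)** The suspension $J_a\to J_{a+1}$, $f\mapsto f\oplus\mathrm{id}$, is transverse to all orbits. It meets every orbit whose linear part is nonzero.

For a set $\tau$ of singularities, $\tau_{\le D}$ denotes its members with $\delta\le D$. If $\tau=\tau_{\le D}$ for some $D$, we call $\tau$ *bounded*, and write $J_a^\tau$ for its set of jets, with $m$ as in (J1).

**Definition 2.2.** A *class* is a set $\tau$ of singularities, containing the smooth germ, such that $J_a^{\tau_{\le D}}$ is Zariski open in $J_a$ for all $a$ and $D$.

The next lemma is a quantitative form of Tougeron's theorem that non-isolated singularities have infinite codimension.

**Lemma 2.3.** *Let $V\subset J_a$ be an irreducible closed invariant subvariety of codimension $r$. Suppose the linear part of its general member has cokernel of dimension $n$. Then $n(n+1)\le r$. If $m$ is large in terms of $r$, the general member defines a singularity with $\delta\le\frac12nr(r+1)^n$.*

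*Proof.* The first claim is the codimension of a determinantal locus. For the second we may assume $n\geq1$. By (J2) we may replace $V$ by a component of its preimage in $J_n$.

Let $F_j$ consist of $n$ general forms of degree $j$. It defines the cone over $j^n$ points, which has $\delta=\frac12n(j-1)j^n$. The cone $V$ meets the span of $F_1,\dots,F_{r+1}$ in a nonzero vector. Rescaling source and target degenerates this vector to its lowest term. Hence $F_j\in V$ for some $j\le r+1$, and the claim follows from the openness in (J1). ∎

### 2.3. Moduli stacks

For $g\ge2$, the line bundle $\omega_C^{3}$ is very ample on each of our curves. Hence $\mathcal M^\tau_{g,b}$ is a quotient stack of finite type. A *model* of it is the variety $B$ of such curves together with a surjection $\mathbb C^{L}\to H^0(\omega_C^3)$. The map $B\to\mathcal M^\tau_{g,b}$ is a bundle whose fibres become arbitrarily highly connected as $L$ grows. We always take $L$ large compared with the degrees under consideration.

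Let $\pi:W\to B$ be the universal curve. Reduced lci curves have unobstructed deformations and no local-to-global obstructions. So $B$ is smooth, and:

**(V)** For each $y\in B$, the Kodaira–Spencer map $T_yB\to\bigoplus_xT^1_{C_y,x}$ is onto.

It follows that $W$ is smooth and that smooth curves are dense in $B$. It also follows that the jets of $\pi$ at distinct points of a fibre are jointly transverse to products of contact orbits; see [Lo] for this deformation theory.

**Theorem 2.4** (Harer, Madsen–Weiss [Ha, MW], with the range of [Bo, RW]). *For $g\ge2$, $b\ge0$ and $3d\le2g$, the Pontryagin–Thom map from the stack $\mathcal M_{g,b}$ of smooth curves with $b$ tangent vectors to its component of $\Omega^\infty\mathrm{MTSO}(2)$ is a $d$-equivalence.*

## 3. Decoupling the Branches of an Immersion

This section isolates the topological part of the argument. As in [BB], we filter by the number of particles and compare subquotients. Here the target is only a fibration over the configuration space, and we mark particles in order to untwist it.

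Let $N$ be a complex vector bundle of rank $c\ge1$ over a CW complex $S$, with Thom space $T$. Let
$$E'\to E\to\Sigma^\infty T$$
be a cofibre sequence of spectra. Since $T$ is simply connected, $\pi_0E'=\pi_0E$. Corresponding components $Y'\subset\Omega^\infty E'$ and $Y\subset\Omega^\infty E$ form a fibre sequence $Y'\to Y\to QT$, where $Q=\Omega^\infty\Sigma^\infty$.

We assume given the following data.

- A proper self-transverse immersion $i:Z\to B$ of smooth varieties. We put $B'=B\setminus i(Z)$.
- A map $s:Z\to S$ and an isomorphism of the normal bundle of $i$ with $s^*N$.
- A map of pairs $(\alpha,\alpha'):(B,B')\to(Y,Y')$, whose image in $[(B,B'),(QT,*)]$ is the Pontryagin–Thom class of $i$.

Let $Z^{(k)}$ be the manifold of ordered $k$-tuples of distinct points of $Z$ with the same image in $B$.

**Theorem 3.1.** *Suppose that $\alpha'$ is a $d$-equivalence, and that for each $k\ge1$ the map*
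$$(\alpha,s^k):Z^{(k)}\to Y\times S^k$$
*is a $(d-(2c-1)k)$-equivalence. Then $\alpha$ is a $d$-equivalence.*

*Proof.* Let $\Gamma=C(\mathbb R^\infty;T)$ be the labelled configuration space, which is weakly equivalent to $QT$ [Se]. View $T$ as the unit disc bundle modulo the sphere bundle. Call a particle *central* if its label lies on the zero section.

Let $\Gamma^{(k)}$ be the space of configurations with an ordered $k$-tuple of central particles marked. Let $\Gamma^{(k)}_j$ be the subspace with exactly $j$ unmarked central particles. Then $\Gamma^{(0)}_0$ is contractible, and
$$\Gamma_j^{(k)}=\Gamma_0^{(k+j)}/\mathfrak S_j. \tag{3.1}$$

The union of the strata of index $\le j$ is open. In it, $\Gamma_j^{(k)}$ has a tubular neighbourhood, consisting of the configurations in which $j$ unmarked labels are strictly shorter than all the other unmarked labels. Shrinking these $j$ labels to zero exhibits the neighbourhood as an open polydisc bundle of complex rank $cj$.

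Following [KS], embed $Z$ in $\mathbb R^\infty$, and extend $i$ to a proper immersion of its normal disc bundle which is injective on each disc. A point $y\in B$ then determines a configuration. It has one particle for each preimage of $y$ in the disc bundle, labelled by the corresponding normal vector. The resulting map $\kappa:(B,B')\to(\Gamma,\Gamma_0^{(0)})$ represents the Pontryagin–Thom class of $i$.

Replace $Y\to QT\simeq\Gamma$ by a fibration $\tilde Y\to\Gamma$. Its restriction to $\Gamma^{(0)}_0$ is equivalent to $Y'$. Choose a subcomplex of $B$ which is a deformation retract of $B'$, and lift a homotopy of pairs. This replaces $\alpha$ by a map $B\to\tilde Y$ which covers $\kappa$ and represents $\alpha'$ on $B'$.

Pulling back to $\Gamma^{(k)}$ gives maps
$$u^{(k)}:Z^{(k)}\to\tilde Y^{(k)},\qquad Z^{(0)}=B.$$
Write $u_j^{(k)}$ for their restrictions over the strata.

Deleting the marked particles and recording their labels identifies $\Gamma^{(k)}$ with $\Gamma\times S^k$ up to weak equivalence. Since $\Gamma$ is a connected $H$-space, adding these particles back is a shearing equivalence. So the map $\Gamma^{(k)}\to\Gamma\times S^k$ which keeps all particles is also a weak equivalence. Therefore $\tilde Y^{(k)}\simeq Y\times S^k$, and $u^{(k)}$ is the map in the hypothesis for $k\ge1$.

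Filter source and target of $u^{(k)}$ by the number of unmarked central particles. The Thom class of $\Gamma^{(k)}_j$ gives a Thom isomorphism in the target, because the target is a fibration over $\Gamma^{(k)}$. It gives one in the source by self-transversality. The $j$-th subquotient of the relative homology of $u^{(k)}$ is therefore
$$H_{*-2cj}\big(u_j^{(k)}\big).$$

Put $q=2c-1$. We show by downward induction on $k\geq1$ that $u_0^{(k)}$ is a $(d-qk)$-equivalence. For large $k$ there is nothing to prove.

Suppose the claim holds for all indices greater than some $k\ge0$. By (3.1), the $j$-th subquotient for $j\ge1$ vanishes in degrees at most
$$d-q(k+j)+2cj=d-qk+j.$$
Hence $H_t(u_0^{(k)})\to H_t(u^{(k)})$ is an isomorphism for $t\le d-qk$. For $k\ge1$ the target vanishes by hypothesis, which completes the induction. For $k=0$ the source is $H_t(\alpha')=0$, which proves the theorem. ∎

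## 4. Decoupling Singular Points

We now construct the spectra $\mathrm{MT}\tau$ and verify the hypotheses of Theorem 3.1, one stratum at a time.

### 4.1. The spectrum of a class

Let $\tau$ be a bounded class. The group $GL_a$ acts on $J_a^\tau$ through the target. Let $\nu_a$ be the tautological bundle on $J_a^\tau/\!\!/GL_a$. Define $\mathrm{MT}\tau$ to be the spectrum with $(2a+2)$-nd space $\mathrm{Th}(\nu_a)$, and with structure maps given by suspension of jets. Increasing $m$ does not change its homotopy type. For an arbitrary class, put
$$\mathrm{MT}\tau=\operatorname{hocolim}_D\mathrm{MT}\tau_{\le D}.$$
For the class of the smooth germ, $J_a^\tau/\!\!/GL_a\simeq\mathbb{CP}^a$, and we recover $\mathrm{MTSO}(2)$.

A *$\tau$-family* is a proper holomorphic map $\pi:W\to B$ of complex manifolds whose fibres are reduced curves with singularities in $\tau$. Choose smoothly varying $m$-jets of coordinates on $W$ and $B$, tangent to the identity of the tangent spaces. The jet of $\pi$ at $x$ then becomes a polynomial map $T_xW\to T_{\pi(x)}B$.

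Choose also an isomorphism $TW\oplus V\cong\mathbb C^{a+1}$, and add $\mathrm{id}_V$ to the jets. We obtain a map $W\to J_a^\tau/\!\!/GL_a$ which pulls $\nu_a$ back to $\pi^*TB\oplus V$. Thus $\nu_a-\mathbb C^{a+1}$ pulls back to the stable normal bundle of $\pi$. The Pontryagin–Thom construction gives
$$\alpha_\pi:B\to\Omega^\infty\mathrm{MT}\tau.$$
These choices are sections of bundles with highly connected fibres. So they extend from closed subsets, and the homotopy class of $\alpha_\pi$ is well defined.

**Lemma 4.1.**

1. *The class $\alpha_\pi$ is natural under transverse holomorphic base change.*
2. *Suppose that two $\tau$-families have the form $W_0\cup(B\times U_1)$ and $W_0\cup(B\times U_2)$. Here the $U_i$ are compact Riemann surfaces with boundary, attached along the same product collar. Then their classes differ by a constant.*

*Proof.* For part 1, factor the base change through its graph. Under a projection, the jets change by suspension. For the inclusion of a submanifold, choose jets of coordinates along the restricted family in which $\pi(z,u)=(\phi(z,u),u)$. Then $(\phi(z,tu),u)$, for $0\le t\le1$, is a path of jets of the same singularity. It ends at the suspended jet of the restricted family. This argument is local on $W$.

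For part 2, take the data on $B\times U_i$ to be pulled back from $U_i$ and equal on the collar. Extend them in the same way over $W_0$. Choose the embeddings in Euclidean space so that a hyperplane separates the two pieces.

Each Pontryagin–Thom loop is then a concatenation of two paths. The first depends only on $W_0$. The second is a path $\gamma_i$, independent of the point of $B$. The two classes differ by the fixed loop $\gamma_1^{-1}\gamma_2$. ∎

By part 1, the classes of the models are compatible. They define $\alpha:\mathcal M^\tau_{g,b}\to Y_g^\tau$, up to an ambiguity which is invisible on finite complexes. A family over a Stein manifold lifts to a model, and the lift is transverse if the total space is smooth. In that case $\alpha$ pulls back to the class of the family.

### 4.2. Elementary strata

Let $\tau'\subset\tau$ be bounded classes. We call $\eta=\tau\setminus\tau'$ an *elementary stratum of codimension $c$* if:

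- $\delta$ and the embedding dimension are constant on $\eta$;
- $J_a^\eta$ is smooth of pure codimension $c+1$ in $J_a$;
- for each $f\in J_a^\eta$, the following map is injective:
$$\mathbb C^{a+1}\to\hat J_a/T_fJ_a^\eta,\qquad v\mapsto\partial_vf. \tag{4.1}$$

By (J1), the tangent space $T_fJ_a^\eta$ contains all terms of degree $m$, so (4.1) is also defined for germs. The last condition says that moving the base point infinitesimally along the curve is never tangent to $\eta$. It therefore depends only on the singularity. By (J2), the conditions can be checked for a single large $a$.

Singular jets have codimension at least two, so $c\ge1$. The cokernels of (4.1) form a bundle $N$ of rank $c$ over
$$S_\eta=\operatorname{hocolim}_aJ_a^\eta/\!\!/GL_a.$$

**Lemma 4.2.** *Every bounded class is the last term of a finite chain of classes, starting from the smooth germ, whose successive differences are elementary.*

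*Proof.* Let $\tau'\subsetneq\tau$ be classes, and take an irreducible component of $J_a^\tau\setminus J_a^{\tau'}$. Let $V$ be a dense invariant open subset of it which is smooth, misses the other components, and has constant $\delta$ and embedding dimension. Consider
$$V\times\mathbb C^{a+1}\to\hat J_a,\qquad(f,z)\mapsto f(\,\cdot-z).$$
Its fibres are finite, because the singularities in question are isolated. So it is generically an immersion. By translation invariance, (4.1) is injective for general $f\in V$. Shrink $V$ to this invariant open locus and add it to $\tau'$. The process stops by Noetherian induction. ∎

**Lemma 4.3.** *Let $\eta=\tau\setminus\tau'$ be elementary. There is a cofibre sequence*
$$\mathrm{MT}\tau'\to\mathrm{MT}\tau\to\Sigma^\infty\mathrm{Th}(N).$$
*Let $B$ be a model of $\mathcal M^\tau_{g,b}$, and let $Z\subset W$ be the locus of points of type $\eta$. Then $Z\to B$ and $\alpha$ provide the data of Section 3.*

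*Proof.* The cofibre is the Thom spectrum over $S_\eta$ of
$$(J_a/TJ_a^\eta)\oplus\nu_a-\mathbb C^{a+1}=\hat J_a/TJ_a^\eta-\mathbb C^{a+1}.$$
By (4.1), this virtual bundle is $N$.

By (V), the jet section is transverse to $\eta$. So $Z$ is a closed submanifold of $W$, and $TW/TZ$ is the pullback of $J_a/TJ_a^\eta$. The derivative of the jet section in a direction $v$ is $\partial_v\pi$ minus its constant term $d\pi(v)$. Along $Z$, the map (4.1) is therefore
$$TW\to\pi^*TB\oplus TW/TZ,\qquad v\mapsto(d\pi(v),\bar v).$$
Its injectivity says that $Z\to B$ is an immersion, and its cokernel $N$ is the normal bundle $TB/TZ$.

Each fibre of $N$ is a quotient of $T^1$, so (V) gives self-transversality. The complement $B'$ is a model of $\mathcal M^{\tau'}_{g,b}$.

Finally, collapsing $\mathrm{MT}\tau$ onto the cofibre replaces the Pontryagin–Thom class of $W$ by that of $Z$, relative to $B'$. The displayed map identifies the resulting normal structure with that of the immersion. ∎

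### 4.3. The decoupling theorem

Keep the notation of Lemma 4.3. The variety $Z^{(k)}$ is a model of $\mathcal M^\tau_{g,b}[\eta,k]$. Put $h=g-k\delta$.

**Theorem 4.4.** *Suppose either that $d=0$ and $h\ge0$, or that $h\ge2$ and $\alpha:\mathcal M^\tau_{h,b'}\to Y_h^\tau$ is a $d$-equivalence for all $b'$. Then*
$$Z^{(k)}\to Y_g^\tau\times S_\eta^k$$
*is a $d$-equivalence.*

We will examine this map one fibre at a time, which avoids any need for equisingularity along $\eta$. We describe the constructions for $k=1$. For general $k$ they are performed at each of the $k$ points.

Put $p=\dim B$ and take $a\gg p$. Let $P\to Z$ be the bundle of $m$-jets of coordinates on $(W,x)$ and $(B,\pi(x))$, with structure group $\mathcal A\subset\mathcal K_p$. Let $GL_{a-p}$ act trivially on $P$, and embed it in $\mathcal K_a$ by acting simultaneously on the suspension variables of source and target. Set
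$$\hat Z=\mathcal K_a\times_{\mathcal A\times GL_{a-p}}P.$$
Taking the suspended jet of $\pi$ gives a $\mathcal K_a$-equivariant morphism
$$j:\hat Z\to J_a^\eta,$$
which is smooth by (V).

The target group $GL_a$ acts freely on $\hat Z$. The fibres of $\hat Z/GL_a\to Z$ are homotopy equivalent to $GL_{a+1}/GL_{a-p}$, so they are highly connected. A section amounts to the choices made in Section 4.1. Thus $j/\!\!/GL_a$ represents $Z\to S_\eta$ in a range which grows with $a$.

Fix $f\in J_a^\eta$. Let $\mathcal O_f$ be its local ring, with maximal ideal $\mathfrak m$ and normalisation $\tilde{\mathcal O}=\prod_1^\rho\mathbb C\{t\}$. Choose $M$ with $t^M\tilde{\mathcal O}\subset\mathfrak m^2$.

Let $\tilde{\mathcal M}$ be the stack of curves in $\mathcal M^\tau_{h,b}$ with $\rho$ further distinct smooth points, and a coordinate modulo $t^M$ at each of them. It is an affine space bundle over $\mathcal M^\tau_{h,b+\rho}$. Replacing $\tilde{\mathcal O}$ by $\mathcal O_f$ at the new points defines a morphism $\tilde{\mathcal M}\to\mathcal M^\tau_{g,b}$. This is the *crimping* construction of [vdW]. Let $\tilde B\to\tilde{\mathcal M}$ be the pullback of the model $B$.

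**Lemma 4.5.** *The spaces $j^{-1}(f)$ and $\tilde B$ are connected by a zigzag of maps over $B$, whose connectivity tends to infinity with $a$.*

*Proof.* Let $Z_f\subset Z$ be the locus of points with singularity $f$. It is smooth by (V). Let $G\subset GL(\ker df)$ be the group of derivatives of automorphisms of the singularity. By (J1), it is also the image of the stabiliser $\mathcal K_{a,f}$.

Let $Z_f'\to Z_f$ be the $G$-torsor of derivatives of isomorphisms $(C_y,x)\cong(f^{-1}(0),0)$. We map both spaces to $Z_f'$.

The bundle $j^{-1}(f)\to Z_f$ has fibre $\mathcal K_{a,f}/GL_{a-p}$. So $j^{-1}(f)\to Z_f'$ has fibre $K/GL_{a-p}$, where $K$ is the kernel of $\mathcal K_{a,f}\to G$. Let $e=\dim\ker df$. Writing $f$ as a suspension shows that $K$ surjects onto
$$GL(\mathbb C^{a+1}/\ker df)=GL_{a+1-e}.$$

We claim that the kernel of this surjection is unipotent. An element of it has unipotent linear part on the source, so it acts unipotently on jets of functions. Its linear part on the target is given by its action on $I/\mathfrak nI$, where $I=(f)$ and $\mathfrak n$ is the maximal ideal of the source. By (J1), no minimal generator of $I$ has zero $m$-jet. So $I/\mathfrak nI$ is a subquotient of the jets of functions, and the action on it is unipotent too. This proves the claim.

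The fibre is therefore homotopy equivalent to $GL_{a+1-e}/GL_{a-p}$, which is $2(a-p)$-connected.

Next, a $\delta$-constant family over a smooth base has a simultaneous normalisation, by Teissier's theorem [CL]. Apply this along the distinguished point over $Z_f$. It shows that $\tilde B\to Z_f$ is a torsor under the group $G'$ of automorphisms of $\tilde{\mathcal O}/t^M$ which preserve $\mathcal O_f/t^M\tilde{\mathcal O}$.

This group is the image of $\mathrm{Aut}(\mathcal O_f)$. Automorphisms which are trivial on $\mathfrak m/\mathfrak m^2$ act unipotently on every finite jet. So $G'\to G$ is onto with unipotent kernel, and $\tilde B\to Z_f'$ has contractible fibres. ∎

**Lemma 4.6.** *If $h\ge2$, the two maps $\tilde B\to\Omega^\infty\mathrm{MT}\tau$, given by the curves before and after crimping, differ by a constant.*

*Proof.* By Jouanolou's trick, replace $\tilde B$ by a smooth affine variety which is an affine space bundle over it. Then pass to its intersection $B_0$ with a large open ball. This is a relatively compact Stein manifold of the same homotopy type.

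Over the affine base, the jets of coordinates extend to functions near the marked sections. Over $B_0$, these functions parametrise discs of a uniform radius. The family before crimping is therefore $W_0\cup(B_0\times\tilde U)$, where $\tilde U$ is a union of discs. The crimped family is $W_0\cup(B_0\times U)$, where $U$ is a fixed representative of $f^{-1}(0)$.

The fibres $U_t=f^{-1}(t)$, for $t$ in a small ball $\Delta\subset\mathbb C^a$, deform $U$ with smooth total space. This deformation is holomorphically trivial near the boundary circles, since annuli are Stein. Gluing it to $W_0\times\Delta$ gives a $\tau$-family over $B_0\times\Delta$ which extends the crimped family.

By homotopy invariance and Lemma 4.1(1), the class of the crimped family equals that of $W_0\cup(B_0\times U_t)$ for a regular value $t$. Now apply Lemma 4.1(2). ∎

*Proof of Theorem 4.4.* For $h\geq2$, Lemma 4.6 and the hypothesis show that $\tilde B\to Y_g^\tau$ is a $d$-equivalence. For $d=0$ it is enough that $\tilde B$ is nonempty, and this holds because we can crimp a smooth curve of genus $h$.

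By Lemma 4.5, every fibre of the smooth morphism $\hat Z^{(k)}\to(J_a^\eta)^k$ maps to $Y_g^\tau$ by a $d$-equivalence. Lemma 2.1 shows that
$$\hat Z^{(k)}\to Y_g^\tau\times(J_a^\eta)^k$$
is a $d$-equivalence. Take homotopy quotients by $GL_a^k$ and let $a\to\infty$. ∎

### 4.4. Homological stability

*Proof of Theorems C and D.* A curve of genus $g$ has $\delta\le g$ at each point. So $\mathcal M^\tau_{g,b}$ is unchanged when $\tau$ is replaced by $\tau_{\le D}$ with $D\ge g$. Since homology commutes with the colimit over $D$, we may assume that $\tau$ is bounded.

Choose a chain $\tau_0\subset\dots\subset\tau_\ell=\tau$ as in Lemma 4.2, and fix $d_0\ge1$. We first find $\Lambda\ge3/2$ such that every stratum of the chain satisfies
$$\delta\le\Lambda(2c-1)\qquad\text{whenever }2c-1\le d_0. \tag{4.2}$$

For a planar singularity, the $\delta$-constant locus in the versal base has codimension $\delta$ [DH]. Hence $\delta\le c$, and we may take $\Lambda=3/2$.

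In general, apply Lemma 2.3 with $r=c+1\le d_0+1$. Since $n\geq1$, it gives $n\le\sqrt{d_0}$. We may therefore take
$$\Lambda=(d_0+2)^{\sqrt{d_0}+2}.$$

We claim that $\alpha$ is a $d$-equivalence on $\mathcal M^{\tau_i}_{g,b}$ whenever $1\le d\le d_0$ and $g\ge\Lambda d$, for all $i$ and $b$. We use induction on $d$, and for fixed $d$ induction on $i$. The case $i=0$ is Theorem 2.4.

For $i>0$, apply Theorem 3.1 to the data of Lemma 4.3 for the stratum $\tau_i\setminus\tau_{i-1}$. The map $\alpha'$ is a $d$-equivalence by induction on $i$. For $k\ge1$, put
$$d_k=d-(2c-1)k<d.$$
If $d_k<0$, there is nothing to check. Otherwise (4.2) gives
$$g-k\delta\ge\Lambda d_k.$$
In particular $g-k\delta\geq0$, and $g-k\delta\geq 2$ if $d_k\geq1$. Theorem 4.4 and the induction on $d$ then supply the required $d_k$-equivalence.

This proves the claim, and Theorem C is the case $d=d_0$. Theorem D follows from Theorems C and 4.4. ∎

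### 4.5. The stable cohomology

*Proof of Theorem A and Corollary B.* By Lemma 2.3, the jets which do not define a singularity with $\delta\le D$ have codimension tending to infinity with $D$, uniformly in $a$. Since $J_a$ is contractible, the spectrum of the class of all singularities has spaces $MU(a)$. It is therefore $\Sigma^{-2}MU$, and $\alpha$ is the usual cobordism class of $\pi$. Theorem C gives the first assertion of Theorem A.

Wilson proved that the components of the even spaces of $MU$ have torsion-free homology concentrated in even degrees [Wi]. This gives Corollary B(1).

For a spectrum $E$ of finite type, the rational cohomology of a component of $\Omega^\infty E$ is the free graded-commutative algebra on $H^{>0}(E;\mathbb Q)$. Under $\alpha$, the Thom class times $s_\lambda$ gives $\kappa_\lambda$. The Schur classes form a basis of $H^*(BU)$, which proves B(2).

For embedding dimension $\le e$, the same codimension argument identifies the base of the Thom spectrum with
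$$X_e=\operatorname{hocolim}_a\{\phi\in\mathrm{Hom}(\mathbb C^{a+1},\mathbb C^a):\dim\ker\phi\le e\}/\!\!/GL_a.$$
We recall the calculation of its cohomology; compare [Pr].

The stratum $\dim\ker\phi=j$ is $BU(j)\times BU(j-1)$, of complex codimension $j(j-1)$. All strata have even cohomology, and their normal Euler classes are not zero divisors. Hence $H^*(BU)\to H^*(X_e)$ is onto, and $H^*(X_e)$ injects into the product of the cohomologies of the strata.

On the $j$-th stratum, the virtual tangent bundle is a difference of bundles of ranks $j$ and $j-1$. So $s_\lambda$ vanishes there if $\lambda_{j+1}\ge j$. It follows that the $s_\lambda$ with $\lambda_{e+1}<e$ span $H^*(X_e)$.

The Poincaré series of the $j$-th stratum, shifted by its codimension, counts the partitions for which $j$ is maximal with $\lambda_j\ge j-1$. Summing over $j\le e$ shows that these spanning classes form a basis. Theorem C now gives B(3), with the linear range for $e\le2$.

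Finally, a complete intersection singularity of embedding dimension at least $n+1$ has multiplicity at least $2^n$. Its $\delta$-invariant is therefore at least $2^n-1$. So for $g<2^n-1$, every curve in $\mathcal M_g^{\rm lci}$ has embedding dimension at most $n$.

Let $\lambda$ be the rectangle with $n+1$ rows of length $n$. Then $s_\lambda$ vanishes on $X_n$, so $\kappa_\lambda=0$ on $\mathcal M_g^{\rm lci}$. On $\Omega^{\infty+2}_gMU$ the corresponding class is a polynomial generator of degree $2n(n+1)-2$. This proves the second assertion of Theorem A. ∎
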